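# Perfect shielding by elliptic systems with regular coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** A medium is a perfect shield for a region if every field excited from the boundary is constant in that region, so that nothing placed there affects the boundary measurements. The known devices that hide an open set exactly have degenerate coefficients.

We prove that symmetric, uniformly elliptic systems in divergence form can be perfect shields while having regular coefficients. In the plane the coefficients can be of class $C^k$ for any finite $k$, and in every higher dimension they can be Hölder continuous with any exponent below one. For these media the full Dirichlet-to-Neumann map cannot distinguish a cavity from a rigid inclusion, or either of them from no inclusion.

**Keywords:** Calderón problem, elliptic system, shielding, unique continuation, localized potentials.

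**2020 Mathematics Subject Classification:** 35R30, 35J47, 35B60.

## 1. Introduction

Calderón's problem [4] asks what the Dirichlet-to-Neumann (DN) map of an elliptic equation reveals about its coefficients. Uniqueness holds for smooth scalar conductivities in dimension $n\ge3$ [22] and for measurable ones in the plane [2]. For systems, it has recently been proved for smooth connection Laplacians, up to gauge [17], and for smooth isotropic elasticity [18].

We are concerned with the most basic form of the question: *can a regular, uniformly elliptic medium hide an open set completely?* The cloaks of [11, 13] hide an open set, but they are degenerate. Uniformly elliptic counterexamples to Calderón's problem were found in [16] and improved in [6, 7], up to the class $W^{1,p}$ with $p<2$. These examples are discontinuous. With continuous coefficients, there are Hölder counterexamples for partial data [8].

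The monotonicity method for detecting inclusions [5, 9, 12] rests on localized potentials [10], which are obtained from unique continuation. Unique continuation can fail for Hölder continuous scalar equations [15, 20] and for smooth equations of higher order [19]. However, these examples only provide particular solutions that vanish on an open set. An inclusion remains visible as long as *one* solution has a non-zero gradient in it, so a shield must extinguish all solutions at once.

We construct such shields for symmetric systems, with $C^k$ coefficients in the plane (Theorem 3.1) and Hölder coefficients in higher dimensions (Theorem 3.2). To our knowledge, these are the first uniformly elliptic shields with continuous coefficients, in any dimension and for any number of components. Our systems have many components, and we do not settle the scalar Hölder case, which is left open in [6].

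We keep from Pliś and Miller [15, 19, 20] the idea of passing a solution to ever higher frequencies in ever thinner layers. There are two new ingredients. The first is a triangular coupling that moves *all* Fourier modes of a component to higher frequencies exactly and simultaneously. It is used to copy a field and then erase the original, in the manner of reversible computation [3]. The second is an arrangement of such layers and their adjoints that stops every solution of a symmetric second-order system.

Section 2 defines the forward problem, and Section 3 states the results. Sections 4–6 develop the tools, which are combined in the proofs in Sections 7–9.

### 1.1. Remarks on notation

We write $n=d+1$, $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $Z=\mathbb R\times\mathbb T^d$. Points of $Z$ are $y=(y_0,\dots,y_d)=(t,x)$, and $D_j=-i\partial_j$. Functions on $Z$ are complex-valued. The inner product of $L^2(\mathbb T^d)$ is $\langle\cdot,\cdot\rangle$, and the Frobenius product of matrices is $F:G$. The positive constant $C$ may change between occurrences.

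## 2. Forward problem with inclusions

Let $\Omega$ be the unit ball of $\mathbb R^n$, and let $B$ be any concentric open ball of smaller radius. A *tensor with $m$ components* is a bounded measurable field $A$ of symmetric linear maps on $\mathbb R^{m\times n}$ such that $AF:F\ge c|F|^2$ for some $c>0$. For $f\in H^{1/2}(\partial\Omega)^m$, let $u_f\in H^1(\Omega)^m$ solve

$$\nabla\cdot(A\nabla u_f)=0\ \text{ in }\Omega,\qquad u_f=f\ \text{ on }\partial\Omega .$$

The DN map $\Lambda(A)$ is the symmetric operator with quadratic form $\mathcal E(f)=\int_\Omega A\nabla u_f:\nabla u_f$.

An *inclusion* is a Borel function $W\colon B\times\mathbb R^{m\times n}\to[0,\infty]$ with $W(\cdot,0)=0$. Its boundary energy is

$$\mathcal E_W(f)=\inf\Big\{\int_{\Omega\setminus B}A\nabla u:\nabla u+\int_BW(\cdot,\nabla u)\ :\ u\in H^1(\Omega)^m,\ u|_{\partial\Omega}=f\Big\}.$$

This covers other tensors in $B$, nonlinear materials, cavities ($W=0$) and rigid inclusions ($W(\cdot,F)=\infty$ for $F\neq0$).

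**Definition 2.1.** A tensor $A$ is a *perfect shield* if it equals the identity in $B$ and near $\partial\Omega$, and $u_f$ is constant in $B$ for every $f$.

## 3. Perfect shields

**Theorem 3.1.** *Let $n=2$ and $k\ge1$. There is a perfect shield of class $C^k(\overline\Omega)$ with $m=8k+4$ components.*

*Proof.* See Section 7. ∎

**Theorem 3.2.** *Let $n\ge3$ and $0<\alpha<1$. There is a perfect shield of class $C^{0,\alpha}(\overline\Omega)$ with $m=2^{2+\lfloor (n-1)/2\rfloor}(1+3^{n-1})$ components.*

*Proof.* See Section 8. ∎

**Corollary 3.3.** *For these tensors, $\mathcal E_W=\mathcal E$ for every inclusion $W$. In particular, $\Lambda(A')=\Lambda(A)$ for every tensor $A'$ that equals $A$ outside $B$.*

*Proof.* See Section 9. ∎

Every harmonic vector field solves the system in $B$, yet only the constants can be approximated there by solutions in $\Omega$. Thus Runge approximation fails completely, and no potential can be localized in $B$.

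**Remark 3.4.** Unique continuation rules out shields for analytic systems, for Lipschitz scalar equations, and for measurable scalar equations in the plane [1]. We do not know whether $C^\infty$ shields exist. Our tensors are not elasticity tensors, and we do not claim that $\Lambda(A)$ is the DN map of the Laplacian.

## 4. First-order operators on a cylinder

Fix Hermitian matrices $\sigma_1,\dots,\sigma_d$ on a complex space $\Sigma$ of dimension $2^{\lfloor d/2\rfloor}$ with $\sigma_j\sigma_l+\sigma_l\sigma_j=2\delta_{jl}$. For $d=1$ take $\sigma_1=1$. We consider functions with values in $\Sigma^M$ and call each factor a *channel*. The operators

$$H=\sum_{j=1}^d\sigma_jD_j,\qquad P_0=\partial_t+H=\sum_{\nu=0}^d\gamma^\nu\partial_\nu,\qquad \gamma^0=1,\quad\gamma^j=-i\sigma_j,$$

act channel by channel. Since $P_0^*P_0=P_0P_0^*=-\Delta$, solutions of $P_0u=0$ or $P_0^*u=0$ are harmonic.

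A *positive mode* is a function $e^{i\xi\cdot x}\eta$ with $\xi\in\mathbb Z^d\setminus\{0\}$ and $(\sigma\cdot\xi)\eta=|\xi|\eta$. A *negative mode* has $(\sigma\cdot\xi)\eta=-|\xi|\eta$ instead. Let $\Pi_\pm$ be the orthogonal projections onto their closed spans. The kernel of $H$ consists of the constants.

Let $X$ be the space of $u\in H^1_{\rm loc}(Z)$ with $\nabla u\in L^2(Z)$, taken modulo constants and normed by $\|\nabla u\|_{L^2}$. Test functions are dense in $X$, and the Fourier transform shows that $P_0\colon X\to L^2(Z)$ is unitary.

A *deformation* is a $C^1$ diffeomorphism $\Phi(t,x)=(\tau(t),\varphi(t,x))$ of $Z$, with $\tau'>0$ and Jacobian $J>0$, which is a translation near each end. Define

$$P_\Phi u=J\,\big(P_0(u\circ\Phi^{-1})\big)\circ\Phi=\sum_{\mu,\nu}\gamma^\nu(\operatorname{cof}D\Phi)_{\nu\mu}\,\partial_\mu u,\qquad q_\Phi(\nabla u)=J\,|\nabla u\,(D\Phi)^{-1}|^2. \tag{4.1}$$

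By the Piola identity, $P_\Phi$ does not change if its coefficients are moved inside the derivatives. As an example,

$$\Phi=(\tau(t),x+\zeta(t)e_1)\quad\text{gives}\quad P_\Phi=\partial_t-\zeta'\partial_1+\tau'H. \tag{4.2}$$

Now let channel $b$ have its own deformation $\Phi_b$, with $\|(D\Phi_b)^{\pm1}\|\le K$. We use $P_\Phi$, $q_\Phi$ and $J$ for the direct sums over the channels. A change of variables shows that $P_\Phi\colon X\to L^2(Z)$ is an isomorphism, and that

$$\int_Z|J^{-1/2}P_\Phi u|^2=\int_Zq_\Phi(\nabla u),\qquad |J^{-1/2}P_\Phi u|^2\le n\,q_\Phi(\nabla u). \tag{4.3}$$

Choose $\varepsilon(K)\in(0,\frac12]$ so small that every operator $Q=\sum_\mu Q^\mu\partial_\mu$ with $\sum_\mu\|Q^\mu\|\le\varepsilon(K)$ satisfies, pointwise,

$$|J^{-1/2}Qu|\le(4\sqrt n)^{-1}q_\Phi(\nabla u)^{1/2}. \tag{4.4}$$

**Definition 4.1.** An operator $P=\sum_\mu\mathcal A^\mu\partial_\mu$ is *$K$-admissible* if $P=P_\Phi+Q$ as above, with continuous, compactly supported *couplings* $Q^\mu$. Its regularity is that of the matrices $D\Phi_b$ and $Q^\mu$. It is *flat* where all $\Phi_b$ are translations and $Q=0$.

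**Lemma 4.2.** *A $K$-admissible $P$ is an isomorphism $X\to L^2(Z)$. There is a bounded, uniformly positive Hermitian form $q(\nabla u)$, with the regularity of $P$, such that*

$$\int_Zq(\nabla u)=\int_Z|J^{-1/2}Pu|^2,\qquad u\in X. \tag{4.5}$$

*Proof.* By (4.3) and (4.4), $\|J^{-1/2}Qu\|_{L^2}\le\frac14\|J^{-1/2}P_\Phi u\|_{L^2}$, so $P$ is invertible. Put

$$q(\nabla u)=q_\Phi(\nabla u)+|J^{-1/2}Pu|^2-|J^{-1/2}P_\Phi u|^2 .$$

Then (4.3) gives (4.5), and

$$q\ge q_\Phi-2|J^{-1/2}P_\Phi u|\,|J^{-1/2}Qu|\ge\tfrac12q_\Phi.\qquad∎$$

We call the non-flat part of an admissible operator a *layer*. Translated layers may be placed in a row, with flat gaps between them. An operator may also be replaced by $P_0$ on one side of a flat gap. Both operations preserve $K$-admissibility and regularity.

Two reflections also preserve them. With $R(t,x)=(t,-x)$, define

- $P^-$ by the coefficients $\mathcal A^\mu(-y)$;
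- $P^\dagger$ by the coefficients $\mathcal A^0(Ry)^*$ and $-\mathcal A^j(Ry)^*$, $j\ge1$.

By (4.1), their deformations are $-\Phi_b(-y)$ and $R\Phi_bR$, respectively. Moreover,

$$\sum_\mu\partial_\mu(\mathcal A^\mu w)=0\quad\text{implies}\quad (P^\dagger)^*(w\circ R)=0 . \tag{4.6}$$

## 5. Absorbers and barriers

Let $M=2N$. Denote by $V$ the sum of the first $N$ channels, and by $V'$ the sum of the remaining ones.

**Definition 5.1.** An admissible $P$ *absorbs* a positive mode $f$ if there are $u\in H^1_{\rm loc}$ and $w\in L^2_{\rm loc}$ with

$$\sum_\mu\mathcal A^\mu\partial_\mu u=0,\qquad\sum_\mu\partial_\mu(\mathcal A^\mu w)=0,$$

which both equal $e^{-tH}f$ to the left of the layer and vanish to its right. It is an *absorber for $V$* if it absorbs all positive modes with values in $V$.

Exchanging the channels turns an absorber for $V$ into one for $V'$. By the reflections and (4.6), an absorber $P$ for $V$ provides four layers. They carry the following solutions for every mode $f$ in $V$ of the indicated sign.

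| Type | Layer | Equation | Sign of $f$ | Left side | Right side |
|---|---|---|---|---|---|
| (a) | $P$ | direct | $+$ | $e^{-tH}f$ | $0$ |
| (b) | $P^\dagger$ | adjoint | $-$ | $e^{tH}f$ | $0$ |
| (c) | $P^-$ | direct | $-$ | $0$ | $e^{-tH}f$ |
| (d) | $(P^\dagger)^-$ | adjoint | $+$ | $0$ | $e^{tH}f$ |

A *direct barrier* is a layer (d) for $V$ followed by a layer (a) for $V'$. An *adjoint barrier* is a layer (c) for $V$ followed by a layer (b) for $V'$.

**Lemma 5.2.** *Let $P$ be admissible and flat near the levels $t_0<t_2$.*

1. *Suppose a direct barrier lies between these levels. If $u\in X$ and $Pu=0$ in a neighbourhood of $\{t\ge t_0\}$, then $\nabla u=0$ for $t>t_2$.*
2. *Suppose an adjoint barrier lies between these levels. If $w\in L^2(Z)$ and $P^*w=0$ in a neighbourhood of $\{t\ge t_0\}$, then $w=0$ for $t>t_2$.*

*Proof.* Suppose $u\in H^1_{\rm loc}$ and $w\in L^2_{\rm loc}$ solve $Pu=0$ and $P^*w=0$ in a slab. Testing the second equation with $\theta(t)u$, for a cut-off $\theta$, shows that

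$$\langle u(t),w(t)\rangle\ \text{ has the same value at all flat levels of the slab.} \tag{5.1}$$

Let $t_1$ be a level in the gap between the two layers of the barrier. Let $P_1$ equal $P$ for $t>t_1$ and $P_0$ for $t<t_1$.

**(1):** Apply (5.1) to $u$ and the solutions (d). It shows that $u(t_1)$ is orthogonal to every positive mode in $V$. Hence the smooth function $\Pi_+u(t_1)$ takes values in $V'$. Let $f_l$ be its Fourier partial sums.

By (a), there are solutions $u_l$ on $t>t_1$ with $u_l(t_1)=f_l$ and $u_l=0$ for $t>t_2$. Put $z_l=u-u_l$ for $t>t_1$, and extend it by $e^{(t-t_1)|H|}z_l(t_1)$ for $t<t_1$. Then $z_l\in X$, and $P_1z_l$ vanishes for $t>t_1$. Computing it for $t<t_1$ gives

$$\|P_1z_l\|_{L^2}^2=2\,\big\||H|^{1/2}(\Pi_+u(t_1)-f_l)\big\|^2_{L^2(\mathbb T^d)}\to0 .$$

Lemma 4.2 implies $\nabla z_l\to0$. Since $z_l=u$ for $t>t_2$, the claim follows.

**(2):** By (5.1) and the solutions (c), $\Pi_-w(t_1)$ takes values in $V'$. Let $f_l$ be its Fourier partial sums, and let $w_l$ be the corresponding solutions (b). Put $z_l=w-w_l$ for $t>t_1$.

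Applying (5.1) with constant $u$ shows that the mean of $z_l(t)$ is the same at all flat levels $t\ge t_1$. It vanishes because $z_l\in L^2$. Extend $z_l$ by $e^{(t-t_1)H}\Pi_+z_l(t_1)$ for $t<t_1$. Integration by parts gives, for every test function $v$,

$$\int_Z P_1v\cdot\overline{z_l}=-\langle v(t_1),\Pi_-w(t_1)-f_l\rangle .$$

The last factor has mean zero and tends to zero. The trace and Poincaré inequalities therefore give $P_1^*z_l\to0$ in the dual of $X$. Hence $z_l\to0$ in $L^2$ by Lemma 4.2, and $w=0$ for $t>t_2$. ∎

The next result uses the duality behind Runge's theorem [14] in reverse.

**Proposition 5.3.** *If there is an absorber for $V$, then there is a perfect shield of the same regularity with $m=4N\dim\Sigma$ components.*

*Proof.* In $t>2$, place an adjoint barrier followed by a direct barrier, both ending before a level $L$. In $t<-2$, place their image under $y\mapsto-y$. Let $P$ be the resulting operator, and let $q$ be its form from Lemma 4.2.

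Take a test function $g$ supported in $|t|<1$ with $\int_Zg=0$. It defines a bounded functional on $X$, so we may set

$$w=(P^*)^{-1}g,\qquad v=P^{-1}(Jw).$$

Apply Lemma 5.2 to $P$ and to $P^-$. Part (2) shows that $w$ vanishes beyond the two adjoint barriers. Hence $Pv=0$ there, and part (1) gives $\nabla v=0$ for $|t|>L$. By polarization of (4.5),

$$\int_Zq(\nabla u,\nabla v)=\int_ZPu\cdot\overline w=\int_Zu\cdot\overline g,\qquad u\in X. \tag{5.2}$$

The torus $\mathbb T^{n-1}$ embeds in $\mathbb R^n$ as a hypersurface. After a translation, a scaling and a radial diffeomorphism of $\Omega$, we obtain a smooth embedding of $\{|t|\le L+2\}$ into $\Omega$ whose image separates $\overline B$ from $\partial\Omega$. We identify this slab with its image, and $\Sigma^M$ with $\mathbb R^m$.

On $|t|\le L+1$, let $A$ be the push-forward of $\operatorname{Re}q$. On $L+1<|t|<L+2$, interpolate between this push-forward and the identity with a smooth cut-off. Elsewhere let $A$ be the identity. This defines a tensor with the required regularity.

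Extend $v$ to $\Omega$ by constants, and subtract a constant so that $v\in H_0^1(\Omega)^m$. Then $\int_\Omega A\nabla u_f:\nabla v=0$. Apply (5.2) to $u_f$, cut off in $|t|>L$. We obtain $\operatorname{Re}\int_Zu_f\cdot\overline g=0$ for all $g$ as above, so $u_f$ is constant in $|t|<1$. By uniqueness for the Dirichlet problem, it is constant in the whole region enclosed by $\{t=0\}$, which contains $B$. ∎

## 6. Transfer of Fourier modes

### 6.1. The plane

Let $d=1$, $D=D_1$ and $r=k+1$. Let $S$ be the shift on $\mathbb C^r$, given by $Se_1=0$ and $Se_{j+1}=e_j$. Fix $\varepsilon\in(0,1)$ and put $b_0=14\pi(r+1)$.

**Lemma 6.1.** *Let $p\ne p'$ be positive integers with $\frac18\le p'/p\le8$, and put $\ell=2\pi(r+1)/p$. Let $\{\beta,\tilde\beta\}=\{0,1\}$ and $\Gamma=1+i\tilde\beta-\varepsilon S$. Suppose $a_j\in\mathbb C\setminus\{0\}$ and $\eta_j\in\mathbb C^r$ satisfy*

$$|\eta_j|\le h\,e^{-(b_0+1)j}|a_j|,\qquad j\ge1,$$

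*and put $v_j=a_je^{ipjx-pj(1+i\beta)t}$. Then there is a smooth $c\colon Z\to\mathbb C^r$, supported in $0<t<\ell$ and satisfying $\|c\|_{C^k}\le Cp^kh$ with $C=C(k)$, that has the following property. For every $j\ge1$, the equation*

$$\partial_tw+\Gamma Dw+c\,Dv_j=0 \tag{6.1}$$

*has a smooth solution that vanishes for $t\le0$ and equals $e^{ip'jx}e^{-p'j\Gamma t}\eta_j$ for $t\ge\ell$.*

*Proof.* Let $\psi_1$ be the convolution of $r$ copies of $(2\pi)^{-1}\mathbf 1_{[0,2\pi]}$ with a smooth probability density supported in $(0,2\pi)$. Put $\psi(t)=p\psi_1(pt)$. The Fourier transform of $\psi_1$ vanishes to order $r$ at the non-zero integers (the Strang–Fix conditions [21]). Thus $\int\psi=1$ and

$$\int\psi(t)\,t^\nu e^{iplt}\,dt=0,\qquad l\in\mathbb Z\setminus\{0\},\quad0\le\nu<r. \tag{6.2}$$

Define

$$c(t,x)=-\psi(t)\sum_{l\ge1}\frac{e^{i(p'-p)lx}}{pl\,a_l}\,e^{pl(1+i\beta)t}\,e^{-p'l\Gamma t}\eta_l .$$

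We have $|p'-p|\ell\le b_0$ and $S^r=0$. Hence the $l$th term, including the factor $\psi$, has $C^\nu$ norm at most $C_\nu p^\nu l^{\nu+r}e^{-l}h$ for every $\nu$. This proves smoothness and the bound.

Fix $j$. The $l$th term of $c\,Dv_j$ has frequency $\kappa=p'l+p(j-l)$, and distinct $l$ give distinct $\kappa$. For the corresponding Fourier coefficient of $w$, equation (6.1) reads

$$\frac{d}{dt}\big(e^{\kappa\Gamma t}w_\kappa\big)=\frac{ja_j}{la_l}\,\psi(t)\,e^{ip(j-l)(\tilde\beta-\beta)t}\,e^{-\varepsilon p(j-l)St}\,\eta_l .$$

Solve this with $w_\kappa(0)=0$. The last exponential is a polynomial in $t$ of degree less than $r$. By (6.2), the right-hand side integrates to $0$ if $l\ne j$, and to $\eta_j$ if $l=j$. This gives the stated value for $t\ge\ell$.

Finally, on $[0,\ell]$ each derivative of $w_\kappa$ is bounded by $e^{-l}$ times a polynomial in $l$. Thus the Fourier series of $w$ converges with all its derivatives. ∎

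### 6.2. Higher dimensions

We fix some profiles once and for all.

- Cover $\mathbb T$ by three open arcs $I_1,I_2,I_3$ of length $5\pi/6$, with a subordinate smooth partition of unity $\chi_1,\chi_2,\chi_3$. Choose smooth $\Psi_\nu\colon\mathbb T\to\mathbb R$ with $\Psi_\nu(z)\equiv z \pmod{2\pi}$ on $I_\nu$ and $-\frac56\le\Psi_\nu'\le1$. For $b\in\{1,2,3\}^d$, set $\chi_b(z)=\prod_j\chi_{b_j}(z_j)$ and $\Psi_b(z)=(\Psi_{b_j}(z_j))_j$.
- Let $\beta\in C_c^\infty(0,1)$ equal $4\pi$ on $[\frac15,\frac45]$. Let $\kappa\in C_c^\infty(\frac15,\frac45)$ take values in $[0,1]$ and equal $1$ on $[\frac25,\frac35]$. Let $\theta$ be smooth and increase from $0$ to $1$ inside $(\frac25,\frac35)$.
- Let $G$ be a Lipschitz function supported in $[0,4\pi]$ with $\int G(z)e^{-ijz}\,dz=-j^{-2}$ for all integers $j\ne0$. For instance, multiply $-(2\pi)^{-1}\sum_{j\neq0}j^{-2}e^{ijz}$ by the hat function on $[0,4\pi]$ of height one.

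Let $p\ne p'$ be positive integers with $\rho=p'/p\in[\frac12,2]$, and let $L\ge1$. Put

$$\Delta=p'-p,\qquad\delta=|\Delta|/p,\qquad T=L/|\Delta| .$$

On $0\le t\le T$ we use a *source* channel $v$, a *target* channel $w$, and $3^d$ *probe* channels $u_b$. Below, $\beta,\kappa,\theta$ and their derivatives are evaluated at $t/T$. For a constant $\lambda>0$, give the probes the deformations

$$\Phi_b=(\lambda t,\varphi_b),\qquad\varphi_b=x+p^{-1}\big(\beta e_1+\kappa\Psi_b(\Delta x)\big).$$

Each $\varphi_b(t,\cdot)$ is a diffeomorphism, since its derivative is diagonal with entries at least $\frac16$. Consider the system

$$\begin{aligned}(\partial_t+\lambda H)v&=0,\\ P_{\Phi_b}u_b&=(pT)^{-1}\beta'G(\beta)\,\partial_1v,\\ (\partial_t+\lambda\rho^{-1}H)w&=\pm(p'T)^{-1}\theta'\sum_b\chi_b(\Delta x)\,\partial_1u_b .\end{aligned} \tag{6.3}$$

The couplings on the right are bounded by $C\delta/L$, and the first derivatives of $\varphi_b-x$ are bounded by $C\delta$. All these functions vanish near $t=0$ and $t=T$, and have Lipschitz constants at most $C\delta|\Delta|$. Here $C$ depends only on $d$.

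**Lemma 6.2.** *Let $v=e^{-\lambda|\xi|t}e^{i\xi\cdot x}\eta$, where $e^{i\xi\cdot x}\eta$ is a positive mode. If $\xi_1=0$, then (6.3) holds with $u_b=w=0$. If $\xi\in p\mathbb Z^d$ and $j=\xi_1/p\ne0$, then it holds with*

$$u_b=\mu(t)\,v(t,\varphi_b(t,x)),\qquad w=\pm\theta\,v(t,\rho x),\qquad \mu(t)=ij\int_0^{\beta}G(z)e^{-ijz}\,dz .$$

*In both cases the equations remain true when all coefficients are moved inside the derivatives.*

*Proof.* The case $\xi_1=0$ is immediate, so let $j\neq0$.

By (4.1), $P_{\Phi_b}$ annihilates $v(t,\varphi_b)$. Wherever $\mu'\ne0$ we have $\kappa=0$. There the coefficient of $\partial_t$ in $P_{\Phi_b}$ is one, and $v(t,\varphi_b)=e^{ij\beta}v$. Hence

$$P_{\Phi_b}u_b=\mu'e^{ij\beta}v=T^{-1}\beta'G(\beta)\,ij\,v,$$

which is the second equation.

Wherever $\theta'\neq0$, we have $\beta=4\pi$, $\kappa=1$ and $\mu=1/(ij)$. Near the support of $\chi_b(\Delta x)$, we also have $\varphi_b\equiv\rho x$ modulo $(2\pi/p)\mathbb Z^d$. Therefore, on this set,

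$$u_b=(ij)^{-1}v(t,\rho x),\qquad\partial_1u_b=p'\,v(t,\rho x). \tag{6.4}$$

The function $v(t,\rho x)$ is well defined on the torus and is annihilated by $\partial_t+\lambda\rho^{-1}H$. The third equation follows from $\sum_b\chi_b=1$.

For the last statement, use the Piola identity and note that the first coupling is independent of $x$. For the second coupling, (6.4) and $\sum_b\chi_b=1$ give $\sum_b\partial_1[\chi_b(\Delta x)]\,u_b=0$ wherever $\theta'\ne0$. ∎

## 7. Proof of Theorem 3.1

Let $r=k+1$ and $N=2r-1$. We construct a $C^k$ layer on $2r$ channels that absorbs all positive modes in one distinguished channel.

This suffices. Place $N$ copies in a row, each acting on one channel of $V$ and on the $N$ channels of $V'$. The result is an absorber for $V$, and Proposition 5.3 gives a shield with $4N=8k+4$ components.

### The form of the operator

Split the channels into two blocks $a\in\{0,1\}$, each identified with $\mathbb C^r$. The distinguished channel is the last one in block $0$. We take $P=\partial_t+\mathcal AD$, where the diagonal blocks of $\mathcal A$ are

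$$\rho_a(t)+i\beta_a(t)-\mathcal N_a(t),\qquad\mathcal N_a=\varepsilon\chi(t)S+s_a(t)\,e_re_1^{\mathsf T},\qquad\beta_0=0,\quad\beta_1=\chi .$$

Here $1\le\rho_a\le10$ and $s_a\ge0$. The smooth cut-off $0\le\chi\le1$ equals one on $[0,t_*]$ and vanishes outside $(-1,t_*+1)$, with $t_*$ determined below. The off-diagonal blocks have the form $c\,e_r^{\mathsf T}$, with $c$ from Lemma 6.1. At any time at most one of them is non-zero.

By (4.2), the terms $\rho_a+i\beta_a$ come from deformations with an absolute bound $K$. Put $\varepsilon=\varepsilon(K)/3$. Provided that

$$s_a\le\varepsilon\quad\text{and}\quad|c|\le\varepsilon, \tag{7.1}$$

the operator is $K$-admissible and $\frac12(\mathcal A+\mathcal A^*)\ge\frac12$.

A block that receives no input has the solutions

$$e^{i\kappa x}\exp\Big(-\kappa\int(\rho_a+i\beta_a)\,dt\Big)\,Y(t),\qquad Y'=\kappa\mathcal N_aY,\qquad\kappa\in\mathbb N. \tag{7.2}$$

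Suppose $Y(t')=e_r$. Since $\mathcal N_a$ has non-negative entries, all components of $Y$ are non-negative and non-decreasing for $t\ge t'$. The last one, $Y_r$, is constant wherever $s_a=0$. Integrating $Y_l'=\kappa\varepsilon\chi Y_{l+1}$ successively for $l=r-1,\dots,1$ gives

$$|Y(t)|\le C\big(1+\kappa(t-t')\big)^{r-1}\,Y_r(t). \tag{7.3}$$

### The stages

Put $p_q=q^3$. Stage $q\ge1$ occupies an interval $[t_q,t_{q+1}]$, with $t_1=0$. We set $t_0=-1$. Block $0$ is called *old* in the odd stages and *new* in the even ones, and block $1$ has the opposite role.

For each $j\ge1$ we construct a solution $u_j$ that equals $e^{ijx-jt}$ in the distinguished channel for $t\le-1$. We maintain the following property, which holds for $q=1$:

> At time $t_q$, the function $u_j$ vanishes in the new block. In the old block it is a non-zero multiple of (7.2), with $\kappa=p_qj$ and $Y(t_{q-1})=e_r$.

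Write $p=p_q$ and $p'=p_{q+1}$, and measure time from $t_q$. The stage consists of three consecutive intervals, of lengths

$$\ell=2\pi(r+1)/p,\qquad T_q,\qquad\ell'=2\pi(r+1)/p'.$$

Outside the middle interval we take $\rho_a=1$ and $s_a=0$. Throughout the stage, $\rho_{\rm new}=1$ and $s_{\rm old}=0$.

The middle interval amplifies the new block relative to the old one. Let $Y$ solve $Y'=p'j\mathcal N_{\rm new}Y$ with $Y(0)=e_r$. The relative gain of the last components is

$$g_j=Y_r(\ell+T_q)\exp\Big(pj\int_0^{\ell+T_q}\rho_{\rm old}\,dt-p'j(\ell+T_q)\Big).$$

We choose the middle interval in one of two ways, depending on parameters $L\ge1$ and $q_0$ that are fixed below.

**Stages $q<q_0$.** Take $T_q=L$ and $s_{\rm new}=0$. Let $\rho_{\rm old}$ be smooth, with mean value $9$ on the middle interval. Since $p'\le8p$,

$$g_j\ge e^{(pL-b_0)j}. \tag{7.4}$$

**Stages $q\ge q_0$.** Put $\vartheta=1/(2r)$, and take

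$$T_q=q^{-1-\vartheta},\qquad\rho_{\rm old}=1,\qquad s_{\rm new}(t)=\bar s\,\zeta\big((t-\ell)/T_q\big),\qquad\bar s=q^{-r(1-\vartheta)} .$$

Here $\zeta\in C_c^\infty(0,1)$ takes values in $[0,1]$ and equals one on $[\frac14,\frac34]$. Then

$$\|s_{\rm new}\|_{C^k}\le Cq^{-r(1-\vartheta)+k(1+\vartheta)}=Cq^{-1/(2r)}. \tag{7.5}$$

Where $\zeta=1$, the matrix $\mathcal N_{\rm new}$ is a weighted cyclic permutation. Its $r$th power is $\mu^rI$, where $\mu=(\varepsilon^{r-1}\bar s)^{1/r}\ge\varepsilon q^{-1+\vartheta}$. With $z=\mu p'jT_q/2\ge\varepsilon qj/2$, positivity gives

$$Y_r(\ell+T_q)\ge\sum_{l\ge0}\frac{z^{rl}}{(rl)!}\ge C^{-1}e^{z}.$$

The last inequality holds because the sum is positive and asymptotic to $e^z/r$. Also, $(p'-p)(\ell+T_q)\le b_0+7q^{1-\vartheta}$. Hence, if $q_0$ is large,

$$g_j\ge e^{\varepsilon qj/4}\qquad\text{for all }j\ge1. \tag{7.6}$$

### Copying and erasing

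Let $a_je^{ipjx}$ be the last old component of $u_j$ at time $0$. On the first interval, apply Lemma 6.1 with this component as the source, the new block as the target, and

$$\eta_j=g_j^{-1/2}a_je_r .$$

The old block is unaffected. Afterwards, the new block contains a non-zero multiple of (7.2), with $\kappa=p'j$ and $Y(0)=e_r$. At time $\ell+T_q$, its last component exceeds that of the old block in modulus by the factor $g_j^{1/2}$.

On the third interval, apply Lemma 6.1 with $p$ and $p'$ exchanged. The source is the last new component, and the target is the old block. Take $\eta_j$ to be minus the Fourier coefficient of the old block at time $\ell+T_q$. By linearity, the old block vanishes at the end of the stage. This establishes the induction property for $q+1$.

Each stage lasts at most $CL$. By (7.3), both applications of the lemma are therefore valid with

$$h_q=\sup_{j\ge1}\ C(Lp_qj)^{r-1}e^{(b_0+1)j}g_j^{-1/2},$$

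and both couplings have $C^k$ norm at most $Cp_q^kh_q$.

For the stages $q<q_0$, estimate (7.4) shows that this bound tends to zero as $L\to\infty$, uniformly in $q$ and $q_0$. Fix $L$ so that it is at most $\varepsilon$. For this $L$, estimate (7.6) shows that the bound for the later stages tends to zero as $q\to\infty$. Together with (7.5), this allows us to fix $q_0$ so that (7.1) holds in every stage.

### Passing to the limit

The lengths of the stages are summable, so $t_q\uparrow t_*<\infty$. For $t\ge t_*$, set $\rho_a=1$, $s_a=0$ and $c=0$. The terms $s_a$ and $c$ from different stages have disjoint supports, and their $C^k$ norms tend to zero. Hence $\mathcal A\in C^k$.

For $t<t_*$, the function $u_j$ is smooth and

$$\frac{d}{dt}\langle Du_j,u_j\rangle=-2\operatorname{Re}\langle Du_j,\mathcal ADu_j\rangle\le-\|Du_j\|^2_{L^2(\mathbb T)} .$$

At $t=t_q$, it has the single positive frequency $p_qj$, so $\langle Du_j,u_j\rangle\ge0$ there. Integrating gives $Du_j\in L^2((0,t_*)\times\mathbb T)$. The equation then gives $u_j\in H^1((0,t_*)\times\mathbb T)$.

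Each fixed Fourier coefficient of $u_j(t_q)$ vanishes for large $q$. Thus the trace of $u_j$ at $t_*$ is zero, and its extension by zero solves $Pu_j=0$. Finally, $w_j=j^{-1}Du_j$ solves $\partial_tw_j+D(\mathcal Aw_j)=0$ and agrees with $u_j$ on both sides of the layer. Every positive mode in the distinguished channel is therefore absorbed. ∎

## 8. Proof of Theorem 3.2

Let $N=1+3^d$. We construct a $C^{0,\alpha}$ layer on a distinguished channel and $N$ auxiliary channels, with the following properties for positive modes in the distinguished channel:

- modes with $\xi_1\ne0$ are absorbed;
- modes with $\xi_1=0$ pass through, up to a positive factor, for both equations in Definition 5.1.

This suffices. A row of $d$ such layers, one for each coordinate direction, absorbs all positive modes in that channel. Repeating this for each channel of $V$, with $V'$ as the auxiliary channels, gives an absorber. Proposition 5.3 then gives the stated value of $m$.

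### The stages

Choose $\vartheta\in(0,1)$ with $\alpha(1+\vartheta)<1$, and define

$$p_1=1,\qquad\Delta_q=\min\{p_q,\lceil q^{1+\vartheta}\rceil\},\qquad p_{q+1}=p_q+\Delta_q .$$

Put $\delta_q=\Delta_q/p_q$, $\rho_q=1+\delta_q$ and $T_q=L/\Delta_q$. Induction gives $\Delta_q\ge q$, so $\Delta_q=\lceil q^{1+\vartheta}\rceil$ for large $q$. Consequently,

$$p_q\asymp q^{2+\vartheta},\qquad\delta_q\asymp q^{-1},\qquad\sum_qT_q<\infty,\qquad\delta_q\Delta_q^\alpha\to0 . \tag{8.1}$$

Of the auxiliary channels, $3^d$ serve as probes. The remaining one and the distinguished channel alternate as the *old* and the *new* channel, the distinguished one being old in stage 1. We call $\tau'$ the *rate* of a channel with deformation $(\tau,\varphi)$.

At the start of stage $q$, all rates equal one. The stage consists of five intervals of length $T_q$.

1. Lower the rate of the new channel to $1/\rho_q$.
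2. Use (6.3) from the old to the new channel, with $(p,p')=(p_q,p_{q+1})$, $\lambda=1$ and the sign $+$.
3. Lower the rate of the probes to $1/\rho_q$.
4. Use (6.3) from the new to the old channel, with $(p,p')=(p_{q+1},p_q)$, $\lambda=1/\rho_q$ and the sign $-$.
5. Restore all rates to one.

In intervals 1, 3 and 5, the rates change according to a fixed smooth monotone profile, $\varphi=x$, and there are no couplings. The stages accumulate at a finite time $t_*$, beyond which the operator is flat.

The deformations have a bound $K$ independent of $q$ and $L\ge1$, and the couplings are bounded by $C/L$. Fix $L$ so large that the operator is $K$-admissible.

In stage $q$, the matrices $D\Phi_b-I$ and $Q^\mu$ are bounded by $C\delta_q$ and have Lipschitz constants at most $C\delta_q\Delta_q$. They vanish at both ends of the stage. Their $C^{0,\alpha}$ norms are thus at most $C\delta_q\Delta_q^\alpha$. By (8.1), the operator is of class $C^{0,\alpha}$.

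### The solutions

A mode with $\xi_1=0$ activates no coupling. It remains in the distinguished channel, where it is only reparametrized in $t$. This proves the second property.

Now let $e^{i\xi\cdot x}\eta$ be a positive mode with $\xi_1\neq0$. Suppose that at the start of stage $q$ the old channel contains $a_qe^{ip_q\xi\cdot x}\eta$, with $a_q>0$, and the other channels vanish. Let $v(t,x)$ be the evolution of this mode at rate one.

By Lemma 6.2, interval 2 creates $v(t,\rho_qx)$ in the new channel and returns the probes to zero. This expression continues to solve the equation of the new channel through interval 4. In that interval, the lemma adds $-v(t,x)$ to the old channel, which therefore vanishes afterwards.

At the end of the stage, only $a_{q+1}e^{ip_{q+1}\xi\cdot x}\eta$ remains, in the new channel, and

$$0<a_{q+1}\le a_qe^{-p_qT_q}=a_qe^{-L/\delta_q}.$$

By (8.1), $a_q$ decays faster than any power of $q$. The integer $j$ in Lemma 6.2 always equals $\xi_1$. Thus, throughout stage $q$, the solution and its gradient are bounded by $C_\xi\,p_qa_q|\eta|$, which tends to zero.

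The extension by zero beyond $t_*$ is therefore locally Lipschitz. By the last statement of Lemma 6.2, it solves both equations of Definition 5.1 for $t<t_*$. It solves them across $t_*$ as well, since it vanishes continuously there. This proves the first property. ∎

## 9. Proof of Corollary 3.3

We compare with the two extreme inclusions, as in [5, 9]. Let $\mathcal E_0$ and $\mathcal E_\infty$ be the energies when $B$ is a cavity and a rigid inclusion, respectively. Then

$$\mathcal E_0\le\mathcal E_W\le\mathcal E_\infty$$

for every inclusion $W$. Since $\nabla u_f=0$ in $B$, the function $u_f$ is a competitor for the rigid inclusion. Hence $\mathcal E_\infty(f)\le\mathcal E(f)$.

For the same reason, $\int_{\Omega\setminus B}A\nabla u_f:\nabla v=0$ for all $v\in H_0^1(\Omega)^m$. Thus $u_f$ minimizes the energy for the cavity, and $\mathcal E_0(f)=\mathcal E(f)$. All the energies therefore coincide. The statement on DN maps follows by polarization. ∎
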